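\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,linktocpage=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\partial}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Ai}{\mathrm{Ai}}
\DeclareMathOperator*{\res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
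\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\title[Resurgence of topological recursion]{Free fermions and resurgence of topological recursion: Hitchin curves, mirror curves, and spin Hurwitz numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that topological recursion is resurgent on smooth spectral curves with simple ramification points and non-degenerate ends, of any genus and any degree. The Borel transforms of the free energy and of the correlation differentials have endless analytic continuation, and the singularities of the former lie at the periods of $y\,dx$. The theorem applies to Hitchin spectral curves and to the mirror curves of toric Calabi--Yau threefolds, so it establishes the conjectured resurgence of the toric topological string. A version for neutral fermions covers the spin Hurwitz numbers with completed cycles. The proof realizes the formal fermionic kernel of the recursion as the Green function of a Cauchy--Riemann operator and finds its Stokes phenomenon by a cohomological argument.
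\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Topological recursion and free fermions}
The topological recursion of Chekhov, Eynard, and Orantin \cite{EO07} produces differentials $\omega_{g,n}$ and numbers $F_g$ from a spectral curve. In many of the problems that it solves the generating function is also a tau-function. Alexandrov and Shadrin \cite{AS23} used neutral fermions to prove an odd version of the recursion for spin Hurwitz numbers, and they pointed out that the general link between the recursion and integrability was not understood. For formal series much of this has been settled since. Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin proved that the recursion is KP integrable on rational curves \cite{ABDKS24a}, and on all curves after the theta-functional corrections of \cite{EM11} are added \cite{ABDKS24b}, as was conjectured in \cite{BE12}. They return to the spin case in \cite{ABDKS26}.

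As a rule, these tau-functions are divergent series in the genus parameter $\hbar$. In this paper we show that the fermionic description also determines their analytic structure.

\subsection{The resurgence conjecture}
The free energy $F=\sum_{g\geq2}F_g\hbar^{2g-2}$ is expected to be resurgent in the sense of \'Ecalle \cite{Eca81}. That is, its Borel transform should have endless analytic continuation, and the singular points should be periods of the form $y\,dx$. This conjecture grew out of the study of matrix models and topological strings at large order \cite{MSW08,DMP11,CESV16}. It is the working hypothesis behind the multi-instanton formulas of \cite{GM23} and behind the proposed relation between Stokes automorphisms and wall-crossing \cite{IM24}; see also \cite{KS22}.

The bound $|F_g|\leq C^g(2g)!$ is proved in \cite{BEG24}. As far as we know, the continuation of the Borel transform has been established only when the answer is explicit or is governed by an ordinary differential equation. The examples include the resolved conifold \cite{PS10,ASTT23}, the curves of hypergeometric type \cite{IK22}, and the Airy curve and its relatives \cite{EGGGL23}. For the neighboring problem of linear differential equations with a small parameter there are general results of Simpson \cite{Sim04} and, in order two, of Nikolaev \cite{Nik24}.

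We prove the conjecture for all smooth spectral curves with simple ramification points that satisfy a completeness condition at infinity, and we prove the corresponding statement for the correlation differentials (Theorem~\ref{thm:main}). The genus and the degree of the curve are arbitrary, and $y$ may be a logarithm. In particular, the theorem holds for all non-degenerate mirror curves of toric Calabi--Yau threefolds. We also find the form of the Stokes phenomenon: the tau-function changes by an exponentially small shift of its characteristics and by an elementary factor (Theorem~\ref{thm:Stokes}). This is the form predicted in \cite{CLT20,IM24}.

Three related questions are left open. We do not prove exponential bounds on the Borel transform, and hence we do not prove Borel summability. We do not identify the Stokes constants with Donaldson--Thomas invariants. We do not treat spectral curves with nodes.

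\subsection{The method and its sources}
The fermionic kernel of the recursion is the Szeg\H{o} kernel of a spin bundle that is reglued at the ramification points by formal Airy series. We replace these series by Airy functions, as in the steepest descent method for Riemann--Hilbert problems \cite{DKMVZ99}. The Stokes matrices of the Airy equation must then be propagated over the curve. This is the role of spectral networks \cite{GMN13} and exponential networks \cite{ESW17,BLR19}, and of the sheaf quantizations of \cite{Kuw20}. Tau-functions of free fermions on spectral networks were proposed in \cite{CLT20,HN24}.

We never draw a network, and we do not classify its degenerations. We solve a Maurer--Cartan equation, as is done for scattering diagrams in \cite{CLM22}, and only up to terms of size $e^{-L/|\hbar|}$. A single cohomology computation (Lemma~\ref{lem:cohomology}) shows that a solution exists for every direction of $\hbar$ and is unique up to a gauge transformation and a shift of the characteristics. An argument of the Ramis--Sibuya type \cite{RS89} then continues the Borel transform along all paths of length less than $L$.

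\subsection{Notation}
Throughout, $t=1/\hbar$. For a direction $\vartheta$ we put $\re_\vartheta s=\re(e^{-i\vartheta}s)$, so that $|e^{-ts}|=e^{-|t|\re_\vartheta s}$ when $\arg\hbar=\vartheta$. The sign $\sim$ denotes an asymptotic expansion as $\hbar\to0$. Commutators are graded, and $[w,z]$ is a path from $w$ to $z$.

\subsection{Organization of the paper}
Section~\ref{S2} lists the assumptions and states the main theorem. Section~\ref{S3} describes the formal fermionic kernel. Section~\ref{S4} solves the Maurer--Cartan equation, and Section~\ref{S5} converts its solutions into analytic tau-functions. The proof of the main theorem is completed in Section~\ref{S6}. Section~\ref{S7} contains the applications.

\section{Spectral curves and resurgent series}\label{S2}

In this section we fix the class of spectral curves and formulate the result.

\subsection{Assumptions}\label{sec:assumptions}
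Let $\Sigma$ be a compact connected Riemann surface of genus $\mathsf g$ with a symplectic basis of cycles $\mathcal A_i,\mathcal B_i$, and let $\Sigma^\circ\subset\Sigma$ be the complement of a finite set. Let $x\colon\Sigma^\circ\to C$ be a branched covering of a Riemann surface. Its degree may be infinite, but it has a finite number $N$ of ramification points, and all of them are simple. Local sections of $x$ are called \emph{sheets}.

Let $\kappa$ be a holomorphic $1$-form on $C$ that is either zero or nowhere vanishing. Let $\lambda$ be a multivalued $1$-form on $\Sigma^\circ$, locally equal to $y\,dx$ with $y$ holomorphic, whose branches differ by integer multiples of $\kappa$. For a mirror curve, $\lambda=\log Y\,dX/X$ and $\kappa=2\pi i\,dX/X$.

A \emph{root} is a pair of sheets $(z,w)$ together with a form $\alpha=\lambda(z)-\lambda(w)+n\kappa$, $n\in\Z$. It is trivial if $z=w$ and $\alpha=0$. For $q\in\Sigma^\circ$ let $\lambda_q$ be the mean of $\lambda$ over the one or two sheets through $q$. It is a holomorphic form near $x(q)$. We make three assumptions.
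\begin{itemize}
\item[(A1)] The map $\lambda\colon\Sigma^\circ\to T^*C/\Z\kappa$ is an injective immersion.
\item[(A2)] Along a path of nontrivial roots with $\int|\alpha|<\infty$, the points $z$ and $w$ stay in a compact subset of $\Sigma^\circ$.
\item[(A3)] Let $p$ be a ramification point. Write the nonzero forms $\lambda_p-\lambda_q+n\kappa$, where $x(q)=x(p)$, as $c(x)\,dx$. Then $1/c$ and $c'/c$ are uniformly bounded on a fixed disc around $x(p)$.
\end{itemize}
By (A1), nontrivial roots have no zeros away from the ramification points. If the degree is finite, then (A3) follows from (A1).

Fix a germ of a primitive of $\lambda$, and let $\Phi$ stand for any of its analytic continuations. Two continuations differ by a local function $f$ on $C$ with $df=n(f)\kappa$; we put $n(f)=0$ if $\kappa=0$. Let $\Gamma$ be the locally constant sheaf of additive groups on $C$ generated by these functions and by the periods of $\kappa$. Its constant sections form the \emph{period group} $\Pi\subset\C$. Thus $\Pi$ is generated by the periods of $\kappa$ and by the integrals of $\lambda$ over the loops in $\Sigma^\circ$ along which $\lambda$ is single-valued. An \emph{action} is a local function on $C$ of the form
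\[
S=\Phi(z)-\Phi(w)+f,\qquad f\in\Gamma .
\]

Near a ramification point $p$ there is, by (A1), a coordinate $\zeta$ in which the deck transformation $\sigma$ is $\zeta\mapsto-\zeta$ and
\begin{equation}\label{eq:zeta}
\Phi=\Phi_p+\tfrac23\zeta^3,\qquad d\Phi_p=\lambda_p .
\end{equation}
We use $\xi=\zeta^2$ as a coordinate on $C$. At an unramified point $q$ we put $\Phi_q=\Phi$.

\subsection{Topological recursion}
Let $\omega_{0,2}=B$ be the Bergman kernel of $\Sigma$ with zero $\mathcal A$-periods. For $2g-2+n>0$ and $I=\{2,\dots,n\}$ the recursion reads
\begin{multline}\label{eq:TR}
\omega_{g,n}(z_1,z_I)=\sum_p\res_{z\to p}\frac{\int_{\sigma z}^zB(z_1,\cdot)}{2(\lambda(z)-\lambda(\sigma z))}\Big(\omega_{g-1,n+1}(z,\sigma z,z_I)\\
+\sum_{\substack{g_1+g_2=g\\ I_1\sqcup I_2=I}}\omega_{g_1,1+|I_1|}(z,z_{I_1})\,\omega_{g_2,1+|I_2|}(\sigma z,z_{I_2})\Big),
\end{multline}
where the terms containing $\omega_{0,1}$ are omitted. The dilaton equation \cite{EO07} is
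\begin{equation}\label{eq:dilaton}
\sum_p\res_{z\to p}\tfrac23\zeta^3\,\omega_{g,n+1}(z,z_1,\dots,z_n)=(2-2g-n)\,\omega_{g,n}(z_1,\dots,z_n).
\end{equation}
For $n=0$ and $g\geq2$ it defines $F_g=\omega_{g,0}$. For $(g,n)=(1,0)$ the left hand side equals $-N/24$, and for $(g,n)=(0,2)$ it vanishes. We put
\[
F=\sum_{g\geq2}\hbar^{2g-2}F_g,\qquad \omega_n=\sum_{g:\ 2g-2+n>0}\hbar^{2g-2+n}\omega_{g,n}.
\]

\subsection{The main theorem}

\begin{definition}[cf.\ \cite{CNP93}]
A series $\sum_{k\ge0} a_k\hbar^k$ is \emph{resurgent with singularities in} $G\subset\C$ if its Borel transform $\sum a_ks^k/k!$ converges near $0$ and has the following property. For every $L>0$ there is a finite set $G_L\subset G$ such that the Borel transform continues analytically along every path of length less than $L$ that starts at $0$ and afterwards avoids $G_L$.
\end{definition}

\begin{theorem}\label{thm:main}
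Assume \textup{(A1)--(A3)}.
\begin{enumerate}
\item The free energy $F$ is resurgent with singularities in the period group $\Pi$.
\item Let $z_1,\dots,z_n\in\Sigma^\circ$ lie over distinct points of $C$ that are not branch values. Then $\omega_n(z_1,\dots,z_n)$ is resurgent with singularities in the group generated by the values of the actions at $x(z_1),\dots,x(z_n)$.
\end{enumerate}
\end{theorem}

The group $\Pi$ is usually dense in $\C$, so the finiteness of the sets $G_L$ is an essential part of the statement.

\section{The formal fermionic kernel}\label{S3}

In this section we characterize the kernel of the recursion by its behavior at the ramification points.

\subsection{The tau-function}
For a $1$-chain $\fc$ with complex coefficients that avoids the ramification points, put
\[
Z(\fc)=\exp\Big(\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\int_\fc\cdots\int_\fc\omega_{g,n}\Big),\qquad Z(0)=e^F .
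\]
Let $H=H^1_c(\Sigma^\circ,\C)$. For $v\in H$ define the characteristics $\mu,\nu\in\C^{\mathsf g}$ by $\oint_{\mathcal A_i}v=2\pi i\nu_i$ and $\oint_{\mathcal B_i}v=-2\pi i\mu_i$. Let $\eta$ be the vector of normalized holomorphic differentials, and let $\mathsf B$ be the period matrix. Following \cite{EM11,BE12}, we define
\begin{equation}\label{eq:tau}
\tau(v;\fc)=\sum_{m\in\Z^{\mathsf g}+\nu}e^{\pi i\,m\cdot\mathsf Bm+2\pi i\,m\cdot(\mu+\int_\fc\eta)}\,Z\Big(\fc+\sum_im_i\mathcal B_i\Big).
\end{equation}
This is a power series in $\hbar$ whose coefficients are entire in $v$. The constant term of $\tau(v;0)$ is a theta function $\theta(v)$, and we put $H^*=\{\theta\neq0\}$. Lift the subspace $\nu=0$ of $H^1(\Sigma,\C)$ linearly to $H$. Then
\begin{equation}\label{eq:average}
Z(\fc)=\int_{\mu\in[0,1]^{\mathsf g},\ \nu=0}\tau(v;\fc)\,d\mu .
\end{equation}

Let $E$ be the prime form. For $v\in H^*$ the \emph{fermionic kernel} is
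\[
K(z,w)=\frac{\tau(v;[w,z])}{\tau(v;0)\,E(z,w)} .
\]
Let $\cS$ be the spin bundle with zero characteristics. A shift of $m$ in \eqref{eq:tau} shows that $K(\cdot,w)$ is a section of $\cS$ with the multipliers $\exp\oint v$. Let $J(z)=d_z\log\tau(v;[w,z])|_{w=z}$ be the regular part of $K$ on the diagonal. Equation \eqref{eq:dilaton} gives
\begin{equation}\label{eq:dtau}
\sum_p\res_p\tfrac23\zeta^3J=\p_t\log\tau(v;0)-\frac N{24t}.
\end{equation}

\subsection{The Airy property}
Let $\psi=\zeta^{-1/2}e^{2t\zeta^3/3}\big(1+\frac{5\hbar}{48\zeta^3}+\cdots\big)$ be the formal solution of $\hbar^2\p_\xi^2\psi=\xi\psi$, and put
\[
u_0=\zeta^{1/2}e^{-2t\zeta^3/3}\,\psi=1+O(\hbar),\qquad u_1=\zeta^{1/2}e^{-2t\zeta^3/3}\,\hbar\p_\xi\psi=\zeta+O(\hbar).
\]
A formal spinor has the \emph{Airy property} at $p$ if it equals $(c_0u_0+c_1u_1)\sqrt{d\zeta}$, where $c_0,c_1$ are power series in $\hbar$ with coefficients holomorphic in $\xi$. Modulo $\hbar$ this means that the spinor is holomorphic at $p$.

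\begin{proposition}\label{prop:formal}
The kernel $K(\cdot,w)$ is the unique formal section of $\cS$ with the multipliers $\exp\oint v$ that has the Airy property at all ramification points, a simple pole with residue one at $w$, and no other singularities. Moreover,
\begin{equation}\label{eq:Fay}
\frac{\tau\big(v;\sum_a[w_a,z_a]\big)}{\tau(v;0)}\,\frac{\prod_{a<b}E(z_a,z_b)E(w_b,w_a)}{\prod_{a,b}E(z_a,w_b)}=\det\big(K(z_a,w_b)\big).
\end{equation}
\end{proposition}

Identity \eqref{eq:Fay} is the KP integrability established in \cite{ABDKS24b}. We give a proof because we need the local statement.

\begin{proof}
Let $\omega^{\Ai}_{g,n}$ be the differentials of the curve $x=\zeta^2$, $y=\zeta$. For a power series $\varphi(\zeta)$ put
\[
Z_{\Ai}(\varphi)=\exp\Big(\sum_{2g-2+n>0}\frac{\hbar^{2g-2+n}}{n!}\res_{\zeta_1,\dots,\zeta_n\to0}\varphi(\zeta_1)\cdots\varphi(\zeta_n)\,\omega^{\Ai}_{g,n}\Big).
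\]
This is the Kontsevich--Witten tau-function, and its times are the Taylor coefficients of $\varphi$. We use two known facts. First, its point of the Sato Grassmannian is spanned by $\xi^ku_0$ and $\xi^ku_1$, $k\geq0$ \cite{KS91,Kon92}. In other words, the Baker function
\begin{equation}\label{eq:Baker}
e^{\varphi(\zeta)}\,Z_{\Ai}\big(\varphi+\log(1-\cdot/\zeta)\big)\sqrt{d\zeta}
\end{equation}
has the Airy property identically in $\varphi$. Second, the graph expansion of the recursion \cite{Eyn14,DOSS14} states that
\begin{equation}\label{eq:graphs}
Z(\fc)=\Big\langle\prod_pZ_{\Ai}(\varphi_{\fc,p}+\phi_p)\Big\rangle .
\end{equation}
Here $\varphi_{\fc,p}$ is the germ at $p$ of a primitive of $\int_\fc B$. The brackets denote the formal Gaussian average over the germs $\phi_p$ with the covariance $C_{pq}=\log E(z,z')-\delta_{pq}\log(\zeta-\zeta')$, written in the coordinates \eqref{eq:zeta}.

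Let $z_1$ be close to $p$, with coordinate $\zeta$. Up to a constant, this endpoint contributes $\delta_{pq}\log(1-\cdot/\zeta)+C_{pq}(\zeta,\cdot)$ to $\varphi_{\fc,q}$. Under the Gaussian average, the shift of the $\phi_q$ by $C_{pq}(\zeta,\cdot)$ is equivalent to the insertion of $\exp(\phi_p(\zeta)-\frac12C_{pp}(\zeta,\zeta))$, and $C_{pp}(\zeta,\zeta)=0$. In the $m$-th term on the left of \eqref{eq:Fay}, the prime forms and the exponential factor depend on $z_1$ through $e^{\varphi'(\zeta)}\sqrt{d\zeta}$, where $\varphi'$ is the contribution of the remaining endpoints and of $\sum m_i\mathcal B_i$. So this term is an average of the expressions \eqref{eq:Baker} with $\varphi=\varphi'+\phi_p$, and it has the Airy property.

Since $\theta(v)\neq0$, there are no holomorphic sections with the given multipliers. By induction on the power of $\hbar$, a formal section with the Airy property is determined by its remaining poles. This proves the first statement. Equation \eqref{eq:Fay} follows by induction on the number of points, if one compares the residues at $z_1=w_b$.
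\end{proof}

\section{Exponential corrections}\label{S4}

In this section we construct the Stokes data for a fixed direction $\vartheta$, and we write $\re$ for $\re_\vartheta$. The exponential $e^{-tS}$ is replaced by a formal symbol $T^S$. We fix a small $r>0$ and call the sets $|\xi|<5r$ the \emph{discs}.

\subsection{A filtered bundle}\label{sec:bundle}
Choose a spin bundle $K_C^{1/2}$ on $C$. Away from the ramification points, $\cS\otimes x^*K_C^{-1/2}$ has a local section $e$ with $e^2=1$. Away from the branch values, let $\cE$ be the bundle on $C$ with the basis $e_z$ indexed by the sheets. Let $\cV$ be the bundle with the basis
\begin{equation}\label{eq:sheetframe}
T^{\Phi(z)+f}e_z,\qquad f\in\Gamma .
\end{equation}
It is a locally free module over the group ring $\C[\Gamma]=\bigoplus\C\,T^f$. We call \eqref{eq:sheetframe} the \emph{sheet frame}.

We now extend $\cE$ and $\cV$ across the branch values. Let $V$ be the space of solutions of $\sa''=t^2\xi\sa$. The substitution $\sa(\xi)=t^{1/6}\sa_1(t^{2/3}\xi)$ identifies it with a fixed two-dimensional space. Put $h=\re\frac23\zeta^3$. In each of the three sectors of the $\zeta$-plane where $h>0$ there is a unique solution asymptotic to $\zeta^{-1/2}e^{-2t\zeta^3/3}$, and this asymptotics persists in the two adjacent open sectors. Denote this solution by $\sa_\zeta$. In a sector where $h<0$, define $\sa_\zeta$ by interpolating between the two neighboring solutions with a smooth partition of unity in $\arg\zeta$. We require that the interpolation take place in a narrow closed \emph{window} inside the sector. The two neighboring solutions differ by a multiple of $\sa_{-\zeta}$.

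The vectors $\sa_\zeta,\sa_{-\zeta}$ form a basis of $V$. We extend the bundles by the rule
\[
e_\zeta=\sa_\zeta,\qquad T^{\Phi(\zeta)+f}e_\zeta=T^{\Phi_p+f}\sa_\zeta ,
\]
where $e_\zeta=\sqrt{2\zeta\,d\zeta}/\sqrt{d\xi}$, so that both sides change sign together with $\zeta^{1/2}$. Constant bases of the spaces $T^{\Phi_p+f}V$ form the \emph{Airy frame}. Thus $\cE$ and $\cV$ are smooth bundles on $C$, and they do not depend on $t$.

The \emph{order} of the vector \eqref{eq:sheetframe} is $\re(\Phi(z)+f)$, and the order of a linear combination is the least order of its terms. In the Airy frame this reads as follows. The sectors $h>0$ project to three sectors $\Delta_k$ that tile the $\xi$-plane, and they determine three distinct lines $\ell_k\subset V$. On the closure of $\Delta_k$, the vector $T^{\Phi_p+f}\sa$ has order $\re(\Phi_p+f)+|h|$ if $\sa\in\ell_k$, and $\re(\Phi_p+f)-|h|$ otherwise. This formula also defines the order at $\xi=0$.

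We consider $\C[\Gamma]$-linear endomorphisms of $\cV$ whose matrices have finitely many nonzero entries. The order of an endomorphism $c$ is the minimum of $\ord(cu)-\ord u$. In the sheet frame, the endomorphisms have a basis indexed by the triples $(z,w,S)$, where $S$ is an action, and the orders are $\re S$. The two frames are related by a locally constant matrix, except that in a window there is an additional factor
\begin{equation}\label{eq:window}
1+\phi\,\mathsf N,\qquad \ord\mathsf N=2|h|,
\end{equation}
with a smooth function $\phi$ and a constant nilpotent $\mathsf N$.

Let $\fL_a$ be the graded space of compactly supported endomorphism-valued forms on $C$ with the following property. Near each point the form is a finite sum of products of a scalar form and a constant section, in either frame, of order greater than $a$ at that point. The scalar forms are smooth on $C$ and holomorphic in $v\in H$. By \eqref{eq:window} the choice of the frame is irrelevant. We have $\fL_a\fL_b\subset\fL_{a+b}$. By compactness, an element of $\fL_a$ belongs to $\fL_{a+\varepsilon}$ for some $\varepsilon>0$, and it stays there when $\vartheta$ is slightly changed.

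Choose closed compactly supported forms $\varpi_v$ on $\Sigma^\circ$ that represent the classes $v\in H$, are linear in $v$, and vanish over the discs. Let $\nabla_v$ be the connection on $\cV$ that equals $d+\varpi_v$ in the sheet frame for $|\xi|>3r$, equals $d$ in the Airy frame for $|\xi|<2r$, and is a convex combination of the two in between. By \eqref{eq:window}, its curvature is traceless and lies in $\fL_\delta$ for some $\delta>0$.

\subsection{Cohomology}

\begin{lemma}\label{lem:cohomology}
If $\delta$ is small enough, then for all $a<b\leq a+\delta$
\[
H^*(\fL_a/\fL_b,\nabla_v)\cong\bigoplus_{\omega\in\Pi,\ a<\re\omega\leq b}T^\omega H^*_c(\Sigma^\circ,\C)\otimes\mathcal O(H).
\]
The classes of degree one and two are represented by diagonal forms that vanish over the discs.
\end{lemma}

\begin{proof}
By \eqref{eq:window}, the windows act trivially on $\fL_a/\fL_b$ outside the \emph{cores} $|\xi|\leq\delta^{2/3}$. So the flat sections of order $>a$ modulo those of order $>b$ form a sheaf $Q$ on $C$. By the Poincar\'e lemma our complex computes $H^*_c(C,Q)$. The coefficient ring $\mathcal O(H)$ plays no role, and we omit it. Outside the cores, $Q$ is the direct image with proper supports of a rank one local system on the part $a<\re S\leq b$ of the Riemann surface of germs $(z,w,S)$.

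Near a branch value, $Q$ is a direct sum of \emph{blocks}. They are the subquotients of $T^S\Hom(V_{q'},V_q)$, where $S=\Phi_q-\Phi_{q'}+f$, the points $q,q'$ run over the fiber, and $V_q$ is $V$ or $\C$. By (A1), either $dS\neq0$, or $q=q'$ and $S$ is a constant $\omega\in\Pi$. In the latter case we split $\operatorname{End}V=\C\oplus\mathfrak{sl}(V)$. In the first two steps we remove the blocks of rank greater than one from the cores without changing the cohomology.

\emph{Step 1: blocks of rank greater than one with $dS\neq0$.} Let $S=S_0+c\xi+\cdots$. By (A3), there are $r',c_0>0$, the same for all these blocks, with the following property. We have $|c|\geq c_0$, and on $|\xi|<2r'$ the order of every nonzero constant section is $\re(S_0+c\xi)$ plus a function that vanishes at $0$ and has Lipschitz constant at most $|c|/100$. We take $\delta$ small compared with $c_0r'$ and with $(r')^{3/2}$.

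If $|\re S_0-a|>|c|r'/2$, the block vanishes on the core. Otherwise, consider the open square with center $0$ and side $2r'$ whose sides are parallel and orthogonal to the gradient of $\re(c\xi)$. Along each segment parallel to the gradient, the order of every nonzero section increases strictly from a value below $a$ to a value above $b$. So on such a segment the sections of order $>a$ form a direct sum of constant sheaves on open terminal subsegments. Their cohomology with compact supports is $\Hom(V_{q'},V_q)$, placed in degree one. The same holds for $b$, and the inclusion induces an isomorphism. Hence the block has no cohomology with compact supports on any segment, and therefore none on the square.

\emph{Step 2: the blocks $T^\omega\mathfrak{sl}(V)$.} Let $U=\{|\xi|<r\}$, and let $M$ be the maximum of $2|h|$ on $\overline U$. We take $\delta<M/4$. If $|\re\omega-a|>M/2$, the block vanishes on the core. Otherwise it equals $\mathcal F_s/\mathcal F_{s'}$ with $|s|,|s'|\leq3M/4$, where $\mathcal F_s\subset\mathfrak{sl}(V)$ is the sheaf of sections of order $>s$.

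Let $\mathfrak n_k\subset\mathfrak b_k$ be the nilpotent and the Borel subalgebras that preserve $\ell_k$. In $\Delta_k$ the order is $2|h|$ on $\mathfrak n_k$, zero on the rest of $\mathfrak b_k$, and $-2|h|$ outside $\mathfrak b_k$. For $s\geq0$, the sheaf $\mathcal F_s$ on $\overline U$ is the sum of the constant sheaves $\mathfrak n_k$ on the sets $\overline U\cap\Delta_k\cap\{2|h|>s\}$. Each of these sets is a closed disc with a closed boundary arc removed, so $\mathcal F_s$ is acyclic on $\overline U$. For $s<0$ there is an exact sequence
\[
0\to\mathcal F_s\to\mathfrak{sl}(V)\to\bigoplus_{k=1}^3\big(\mathfrak{sl}(V)/\mathfrak b_k\big)_{Z_k}\to0,\qquad Z_k=\overline U\cap\Delta_k\cap\{2|h|\geq-s\},
\]
where the sets $Z_k$ are closed and contractible. A traceless matrix that preserves three distinct lines is zero. So the map $\mathfrak{sl}(V)\to\bigoplus_k\mathfrak{sl}(V)/\mathfrak b_k$ is an isomorphism, and $\mathcal F_s$ is again acyclic on $\overline U$.

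On $\p U$, the block is a sum of constant sheaves on half-open arcs and, possibly, of a rank one local system with monodromy $-1$. These are acyclic too. Hence the block has no cohomology with compact supports on $U$.

\emph{Step 3: the remaining sheaf.} Restrict the blocks of Steps 1 and 2 to the open squares and discs described there, extend them by zero, and divide $Q$ by the sum of these acyclic subsheaves. The quotient is the direct sum of two sheaves.

The first one comes from the constant actions. It is the sum, over $\omega\in\Pi$ with $a<\re\omega\leq b$, of copies of $x_!\C_{\Sigma^\circ}$ from which the $\sigma$-odd part over the discs $U$ has been removed. The odd part has monodromy $-1$ and is acyclic. So this summand gives the stated cohomology, with the stated representatives.

The second one is the direct image of a local system on $Y\cap\{\re S>a\}$. Here $Y$ is the set of germs of nonconstant actions with $a\leq\re S\leq b$ that lie outside the removed squares and discs. The form $dS$ has no zeros on $Y$. Moreover, $Y$ meets the boundary of a square only along the two sides parallel to the gradient, and it meets a circle $\p U$ only where $2|h|\leq3M/4$. Along these boundary arcs $|d\re S|\geq|dS|/2$. Hence there is a smooth vector field $\mathsf v$ on $Y$, tangent to these arcs, with $\mathsf v(\re S)=1$ and $|\mathsf v(S)|\leq2$. By (A2) its trajectories do not escape to infinity. So $Y\cap\{\re S>a\}$ is a product with the half-open interval $(a,b]$, and its cohomology with compact supports vanishes.
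\end{proof}

\subsection{The Maurer--Cartan equation}
Fix $L>0$. A connection $\nabla=\nabla_v+A$ with $A\in\fL_0$ is called \emph{$L$-flat} if $\nabla^2\in\fL_L$. A \emph{shift} is a finite sum $c=\sum c_\omega(v)T^\omega$, where $\omega\in\Pi$, $\re\omega>0$, and the maps $c_\omega\colon H\to H$ are holomorphic. The connection $\nabla(v+c)$ is defined by Taylor's formula. This series, as well as the inverse of an element of $1+\fL_0$, is finite modulo $\fL_L$, and we truncate it accordingly.

\begin{proposition}\label{prop:MC}
There exists an $L$-flat connection. For any two $L$-flat connections $\nabla$ and $\nabla'$ there are a shift $c$ and a gauge transformation $g\in1+\fL_0$ such that
\begin{equation}\label{eq:unique}
\nabla'(v)\equiv g^{-1}\,\nabla(v+c)\,g\mod\fL_L .
\end{equation}
\end{proposition}

\begin{proof}
We start with $A=0$. Suppose that $A\in\fL_\delta$ and $\nabla^2\in\fL_a$ with $a\geq\delta$. By the Bianchi identity, $\nabla^2$ is a cocycle in $\fL_a/\fL_{a+\delta}$. Since $\Sigma^\circ$ is connected, Lemma~\ref{lem:cohomology} shows that its class is determined by the integrals over $C$ of the coefficients of $T^\omega$ in $\tr\nabla^2$. These integrals vanish, because $\tr\nabla^2=d\tr A$. So we can add an element of $\fL_a$ to $A$ and achieve $\nabla^2\in\fL_{a+\delta}$. Finitely many steps give an $L$-flat connection.

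For the second statement, decrease $\delta$ so that $A,A'\in\fL_\delta$. Suppose that $\nabla'-\nabla\in\fL_a$ with $\delta\leq a<L$, and put $b=\min(a+\delta,L)$. Then $\nabla'-\nabla$ is a cocycle in $\fL_a/\fL_b$. By Lemma~\ref{lem:cohomology} it is congruent to $[\nabla_v,\epsilon]+\varpi_c$, where $\epsilon\in\fL_a$ and $c$ is a shift of order $>a$. Replace $\nabla$ by $(1+\epsilon)^{-1}\nabla(v+c)(1+\epsilon)$. This connection is $L$-flat and agrees with $\nabla'$ modulo $\fL_b$. Finitely many steps give \eqref{eq:unique}.
\end{proof}

\begin{remark}\label{rem:windows}
The proposition also compares connections built with different windows. Indeed, two choices of $\sa_\zeta$ differ by a factor of the form \eqref{eq:window}. If we cut it off in the annulus $2r<|\xi|<3r$, we get an isomorphism of the two bundles that preserves the order and changes $\nabla_v$ by an element of $\fL_0$. It commutes with the operations $\sS$, $\sd$, and $\rho$ of the next section.
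\end{remark}

\section{Sectorial tau-functions}\label{S5}

In this section we substitute $e^{-tS}$ for $T^S$. An $L$-flat connection becomes a Cauchy--Riemann operator, and we study its kernel and its determinant.

All estimates hold for $\arg\hbar$ close to $\vartheta$, uniformly for $v$ in a compact subset of $H^*$. A quantity is \emph{negligible} if it is $O(e^{-(L+\varepsilon)|t|})$ for some $\varepsilon>0$. By the Cauchy estimates, so are its derivatives in $t$ and $v$. A function is \emph{elementary} if it is a finite sum $\sum P_\omega(v,t)e^{-\omega t}$, where $\omega\in\Pi$ is zero or has $\re\omega>0$, and $P_\omega$ is a polynomial in $t$ with coefficients holomorphic on $H^*$.

\subsection{The Cauchy--Riemann operator}
Let $\chi(\xi)$ be a smooth function equal to $1$ for $|\xi|<3r$ and to $0$ for $|\xi|>4r$, and put $\tilde\Phi=\Phi-\sum_p\frac23\chi\zeta^3$. Choose a smooth multivalued function $l$ on $\Sigma^\circ$, constant on the discs around the ramification points, such that $\lambda-l\kappa$ is single-valued. If $\kappa=0$, take $l=0$. Define two operators $\sS,\sd$ on $\cV$ and a map $\rho\colon\cV\to\cE$ by their action on $u=T^{\Phi+f}e$:
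\[
\sS u=(\tilde\Phi+f)\,u,\qquad \sd u=(l+n(f))\,u,\qquad \rho(u)=e^{-t(\tilde\Phi+f)}e .
\]
For $|\xi|<3r$ the three scalar factors are the same on the sheets $\pm\zeta$, so these maps extend across the branch values. The map $\rho$ induces a map of endomorphisms, with $\rho(T^f)=e^{-tf}$.

A connection $\nabla=\nabla_v+A$ defines a connection $D$ on $\cE$ by
\begin{equation}\label{eq:D}
D\circ\rho=\rho\circ(\nabla-t\kappa\,\sd).
\end{equation}
For $|\xi|>3r$ we have $D=d+\varpi_v+t(d\tilde\Phi-l\kappa)+\rho(A)$ in the frame $e_z$. Outside a compact subset of $\Sigma^\circ$, the operator $D^{0,1}$ on $\cE\otimes K_C^{1/2}$ is the usual operator $\bar\p$ on $\cS$. We let it act on the sections that extend smoothly to $\Sigma$.

\begin{lemma}\label{lem:realization}
For small $\hbar$ there is an identification of $\cE\otimes K_C^{1/2}$ with $x_*\cS$, tautological outside the discs, with the following properties.
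\begin{enumerate}
\item If $\beta\in\fL_a$, then $\rho(\beta)$ and its derivatives are $O(e^{-(a+\varepsilon)|t|})$ for some $\varepsilon>0$. The coefficients of $D$ grow at most polynomially in $t$.
\item For $v\in H^*$ the operator $D^{0,1}$ is invertible. For $|\xi|>2r$ its Szeg\H{o} kernel is asymptotic to $e^{-\int_w^z\varpi_v}K(z,w)$. A negligible change of $D$ gives a negligible change of the kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
For $|\xi|>2r$ we send $e_z$ to $e^{t(\tilde\Phi-\Phi)}e_z$. For $|\xi|<r$ we send $\sa\sqrt{d\xi}$, $\sa\in V$, to
\[
\tfrac1{\sqrt2}\big(\zeta\,\sa(\xi)-\hbar\,\sa'(\xi)\big)\sqrt{d\zeta}.
\]
By the asymptotics of the Airy functions, on the annulus $r\leq|\xi|\leq2r$ the first map is the second one followed by a matrix $1+O(\hbar)$. This matrix has an asymptotic expansion, which sends $\sqrt{d\zeta}$ and $\zeta\sqrt{d\zeta}$ to $u_0\sqrt{d\zeta}$ and $u_1\sqrt{d\zeta}$. We interpolate between the two maps with a cut-off function.

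Under this identification, the image of a constant section of $\cV$ of order $a$ is bounded by a power of $|t|$ times $e^{-a|t|}$. The Wronskian of two solutions is a constant multiple of $t$, so the same bound holds for endomorphisms. Together with the Airy equation this proves (1).

We now have $D^{0,1}=\bar\p+\varpi_v^{0,1}+O(\hbar)$. The last term is an operator of order zero with an asymptotic expansion in every Sobolev norm. The unperturbed operator is invertible because $\theta(v)\neq0$, and the Neumann series inverts $D^{0,1}$. To obtain the kernel, take $(x-x')^{-1}$ times a local holomorphic frame, cut it off, and correct it by the inverse operator. Only finitely many sheets are coupled, so this also works in infinite degree. Thus the kernel depends holomorphically on the perturbation and has an asymptotic expansion. After multiplication by $e^{\int\varpi_v}$, the expansion has the properties that characterize $K$ in Proposition~\ref{prop:formal}.
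\end{proof}

Near the diagonal the Szeg\H{o} kernel has the form
\[
\frac{\sqrt{dx\,dx'}}{x-x'}\Big(1+\mathsf J\,(x-x')+\mathsf J'\,(\bar x-\bar x')+O(|x-x'|^2)\Big).
\]
The operator $\p^K=\p-\mathsf J\,dx$ is independent of the frame and of the coordinate. It is a holomorphic connection, that is, $[D^{0,1},\p^K]=0$. Put $\Theta=D^{1,0}-\p^K$.

We use Quillen's description of the determinant \cite{Qui85}: if $\p_1$ is a fixed $(1,0)$-connection, then
\begin{equation}\label{eq:Quillen}
\int_C\tr\big(\delta D^{0,1}\wedge(\p_1-\p^K)\big)
\end{equation}
is a closed $1$-form on the space of invertible operators $D^{0,1}$. Indeed, its variation is the principal value of the double integral of the trace of two variations of $D^{0,1}$ alternating with two Szeg\H{o} kernels, and this expression is symmetric.

\subsection{The determinant and its anomaly}
We allow $A$ to depend polynomially on one more parameter $\varsigma$, and we let $u,u'$ run over the coordinates on the space of $(t,v,\varsigma)$. Put $\hat\p_t=\p_t-\sS$, and $\hat\p_u=\p_u$ for $u\neq t$. Then $\p_u\circ\rho=\rho\circ\hat\p_u$, and the operators $\hat\p_u$ commute with each other and with $\sd$. Define
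\[
\beta_u=[\hat\p_u,\nabla-t\kappa\,\sd],\qquad \gamma=[\sd,\nabla].
\]
These $1$-forms are $\C[\Gamma]$-linear and do not depend on $t$. Each of them is the sum of a diagonal form of order zero and an element of $\fL_0$. We have $\p_uD=\rho(\beta_u)$.

Let $\tr_n$ be the part of the trace that contains the symbols $T^f$ with $n(f)=n$. Then $\tr_n[\sd,\beta]=n\tr_n\beta$. Define a $1$-form $\Xi=\sum\Xi_u\,du$ by
\begin{equation}\label{eq:Xi}
2\pi i\,\Xi_u=\int_C\tr(\p_uD\wedge\Theta)+\sum_{n\neq0}\frac1n\int_C\rho\tr_n(\gamma\wedge\beta_u).
\end{equation}
Both integrands have compact support. The second term is absent if $\kappa=0$. Its purpose is to cancel the anomaly caused by the multivaluedness of $\lambda$.

\begin{lemma}\label{lem:Xi}
The form $\Xi$ has the following properties.
\begin{enumerate}
\item The coefficients of $d\Xi$ are elementary.
\item If $\nabla$ is $L$-flat and $\p_\varsigma\nabla\equiv[\nabla,\epsilon]\bmod\fL_L$ with $\epsilon\in\fL_0$, then $\Xi_\varsigma$ is elementary up to a negligible term.
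\item $\Xi_t\sim\p_t\log\tau(v;0)-N/(24t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since \eqref{eq:Quillen} is closed, the first term of \eqref{eq:Xi} contributes
\[
\int\tr\big(\p_{u'}D^{0,1}\wedge\p_uD^{1,0}-\p_uD^{0,1}\wedge\p_{u'}D^{1,0}\big)=-\int\rho\tr(\beta_u\wedge\beta_{u'})
\]
to $2\pi i(\p_u\Xi_{u'}-\p_{u'}\Xi_u)$. We have $[\hat\p_u,\gamma]=[\sd,\beta_u]$, and $[\hat\p_u,\beta_{u'}]$ is symmetric in $u,u'$. So the second term contributes
\[
\sum_{n\neq0}\frac1n\int\rho\tr_n[\sd,\beta_u\wedge\beta_{u'}]=\sum_{n\neq0}\int\rho\tr_n(\beta_u\wedge\beta_{u'}).
\]
The total is $-\int\rho\tr_0(\beta_u\wedge\beta_{u'})$. It is elementary, because $\tr_0$ contains only constant exponents.

(2) We compute modulo negligible terms. By \eqref{eq:D}, $\p_\varsigma D^{0,1}=[D^{0,1},\rho(\epsilon)]$ and $[D^{0,1},\Theta]=D^2=-t\kappa\wedge\rho(\gamma)$. After integration by parts, the first term of \eqref{eq:Xi} becomes $t\int\kappa\wedge\rho\tr(\epsilon\gamma)$.

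Since $[\nabla,\gamma]=[\sd,\nabla^2]\in\fL_L$, we may replace $\tr_n(\gamma\wedge[\nabla,\epsilon])$ by $-d\tr_n(\epsilon\gamma)$. On the image of $\tr_n$ we have $\rho\circ d=(d+tn\kappa)\circ\rho$. So the second term becomes $-t\sum_{n\neq0}\int\kappa\wedge\rho\tr_n(\epsilon\gamma)$. The total is $t\int\kappa\wedge\rho\tr_0(\epsilon\gamma)$, which is elementary.

(3) Up to exponentially small terms, the second term of \eqref{eq:Xi} vanishes and $\p_tD^{0,1}=-\sum_p\frac23\zeta^3\,\bar\p\chi$. On the support of $\bar\p\chi$, Lemma~\ref{lem:realization} shows that the diagonal entries of $\Theta$ are asymptotic to $J+t(\lambda-l\kappa)$. By the Stokes formula $\Xi_t\sim\sum_p\res_p\frac23\zeta^3J$, and it remains to use \eqref{eq:dtau}.
\end{proof}

By the last statement we can define
\begin{equation}\label{eq:f}
f(v,t)=\int_\infty^t\Big(\Xi_t+\frac N{24t}\Big)dt\ \sim\ \log\frac{\tau(v;0)}{\theta(v)} .
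\end{equation}

\subsection{The Stokes phenomenon}
By Proposition~\ref{prop:MC} every direction has an $L$-flat connection, and this connection remains $L$-flat on an open arc of directions. Choose a finite subcover of the circle. We obtain cyclically ordered directions $\vartheta_j$ and connections $\nabla_j$ such that $\nabla_j$ is $L$-flat in a neighborhood of the closed sector $U_j$ between $\vartheta_{j-1}$ and $\vartheta_j$. We may assume that all sectors are acute. Let $f_j$ be the function \eqref{eq:f} of $\nabla_j$, and let $K_j$ be its Szeg\H{o} kernel.

\begin{theorem}\label{thm:Stokes}
Near the ray $\arg\hbar=\vartheta_j$ we have, up to negligible terms,
\begin{align}
f_{j+1}(v,t)&=f_j(v',t)+\sum_\omega P_\omega(v,t)\,e^{-\omega t},\label{eq:jumpf}\\
K_{j+1}(x,x';v)&=\rho(g)(x)^{-1}\,K_j(x,x';v')\,\rho(g)(x'),\label{eq:jumpK}
\end{align}
where $v'=v+\sum_\omega c_\omega(v)\,e^{-\omega t}$ and $g\in1+\fL_0$. The sums are finite and run over periods $\omega\in\Pi$ with $\re_{\vartheta_j}\omega>0$. The maps $c_\omega$ are entire, and the $P_\omega$ are polynomials in $t$ with coefficients holomorphic on $H^*$.
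\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:MC} and Remark~\ref{rem:windows} to $\nabla_j$ and $\nabla_{j+1}$ in the direction $\vartheta_j$. Up to negligible terms, the connection $D$ of $\nabla_j(v+c)$ is the connection $D$ of $\nabla_j$ taken at $v'$. So \eqref{eq:jumpK} follows from Lemma~\ref{lem:realization}. By the chain rule, the form $\Xi$ of $\nabla_j(v+c)$ is the pull-back of the form $\Xi^j$ of $\nabla_j$ under the map $(t,v)\mapsto(t,v')$, with the same accuracy.

The form $\Xi^j-df_j+\frac N{24}\,dt/t$ has no $dt$ component. By Lemma~\ref{lem:Xi}(1), its derivative in $t$ is elementary. So the form itself is elementary, and by Taylor's formula its pull-back is elementary up to a negligible term.

Now join $\nabla_j(v+c)$ to $\nabla_{j+1}$ by the gauge transformations $1+\varsigma(g-1)$, $0\leq\varsigma\leq1$. By Lemma~\ref{lem:Xi}(1) and (2), $\p_\varsigma\Xi_t$ is elementary up to a negligible term. Hence the same is true for the derivative in $t$ of $f_{j+1}(v,t)-f_j(v',t)$. The asymptotic expansion of this difference is zero, so the term with $\omega=0$ is absent. Integration from $t=\infty$ gives \eqref{eq:jumpf}.
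\end{proof}

\section{Analytic continuation in the Borel plane}\label{S6}

In this section we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:Stokes}.

\subsection{A criterion}
We keep $L$ and the sectors $U_j$. For each $j$ fix a finite set $\Omega_j$ in the half-plane $\re_{\vartheta_j}s>0$. A \emph{cochain} is a collection $\varphi=(\varphi_j)$, where $\varphi_j$ is holomorphic for small $\hbar$ in a sector containing $U_j$ and grows at most polynomially in $t$. A set $\mathcal M$ of cochains is \emph{closed} if for every $\varphi\in\mathcal M$ and every $j$ there are $\varphi^\omega\in\mathcal M$ such that
\begin{equation}\label{eq:closed}
\varphi_{j+1}-\varphi_j=\sum_{\omega\in\Omega_j}e^{-\omega t}\varphi^\omega_j+(\text{negligible})
\end{equation}
near the ray $\vartheta_j$. Let $\delta$ be the minimum of $\re_{\vartheta_j}\omega$ over all $j$ and $\omega\in\Omega_j$. Let $\Omega^{(m)}$ be the finite set of sums of at most $m$ elements of $\bigcup\Omega_j$, including $0$.

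\begin{lemma}\label{lem:Borel}
Let $\varphi$ belong to a closed set, and suppose that all $\varphi_j$ have the same expansion $\sum_{k\geq0}a_k\hbar^k$. Let $m\delta\geq L$. Then $\sum a_ks^k/k!$ converges near $0$ and continues along every path of length less than $L$ that starts at $0$ and afterwards avoids $\Omega^{(m+1)}$.
\end{lemma}

\begin{proof}
For $\psi\in\mathcal M$ put
\[
\check\psi_j(s)=\int\psi_j(\hbar)\,e^{s/\hbar}\,\frac{d\hbar}\hbar ,
\]
where the path leaves $0$ along a ray in $U_j$ and ends at a fixed point of $U_j$. By rotating the ray we see that $\check\psi_j$ is holomorphic in the union $W_j$ of the half-planes $\re_\vartheta s<0$, $\vartheta\in[\vartheta_{j-1},\vartheta_j]$. In the half-plane $\re_{\vartheta_j}s<0$, relation \eqref{eq:closed} gives
\begin{equation}\label{eq:switch}
\check\psi_{j+1}(s)-\check\psi_j(s)=\sum_{\omega\in\Omega_j}\check\psi^\omega_j(s-\omega)+\big(\text{a function holomorphic for }\re_{\vartheta_j}s<L\big).
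\end{equation}

We claim that every $\check\psi_j$ continues along every path that starts in $W_j$, has length less than $\min(L,k\delta)$, and avoids $\Omega^{(k)}$. We use induction on $k$; for $k=0$ there is nothing to prove. The path avoids $0$. So it can be divided into finitely many pieces such that each piece lies in some $W_i$, and each passage between $W_i$ and $W_{i+1}$ occurs at a point with $\re_{\vartheta_i}s<0$. At such a point we apply \eqref{eq:switch}. The last term of \eqref{eq:switch} is holomorphic along the rest of the path, whose length is less than $L$. For the other terms, $s-\omega$ stays in $W_i$ while $s$ travels a further distance $\delta$. What remains of the path after that has length less than $(k-1)\delta$, and its translate by $-\omega$ avoids $\Omega^{(k-1)}$. The induction hypothesis applies to it, and the claim follows.

The Cauchy theorem in the sectors $U_j$ gives, for a small $\varrho>0$,
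\[
2\pi i\,a_k=\oint_{|\hbar|=\varrho}\varphi\,\frac{d\hbar}{\hbar^{k+1}}+\sum_j\int_0^{\varrho e^{i\vartheta_j}}(\varphi_{j+1}-\varphi_j)\,\frac{d\hbar}{\hbar^{k+1}} .
\]
Hence the Borel transform converges for $|s|<\min(\delta,L)$. It is the sum of $\frac1{2\pi i}\sum_{j,\omega}\check\varphi^\omega_j(s-\omega)$ and a function holomorphic for $|s|<L$. It remains to apply the claim with $k=m$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Choose the discs and the supports of the forms $\varpi_v$ so that they avoid the given points. Fix $L$. Consider the algebra $\mathcal M_1$ of cochains depending on $v$ that is generated by
\begin{itemize}
\item the variable $t$ and the holomorphic functions on $H^*$;
\item the cochains $(f_j)$ and $(e^{f_j})$;
\item the matrix entries of $K_j(x(z_a),x(z_b))$, $a\neq b$, and of the regular parts $\mathsf J_j(x(z_a))$;
\item all derivatives of these cochains in $v$.
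\end{itemize}
For statement (1) we omit the third item.

At the point $x(z_a)$, the entries of $\rho(g)-1$ and of its derivative are finite sums of exponentials $e^{-tS(x(z_a))}$ with $\re_{\vartheta_j}S(x(z_a))>0$. The coefficients are polynomial in $t$ and entire in $v$. Take these exponents together with the periods that occur in Theorem~\ref{thm:Stokes}, and let $\Omega_j$ be the finite set of their nonempty sums $\omega$ with $\re_{\vartheta_j}\omega\leq L$. Expand \eqref{eq:jumpf} and \eqref{eq:jumpK} by Taylor's formula and differentiate them in $v$. This shows that $\mathcal M_1$ is closed, uniformly on compact subsets of $H^*$.

Next we remove the dependence on $v$. The domain of integration in \eqref{eq:average} may meet the theta divisor. However, for every $v_0\in H$ there is a vector $v_1$ such that the circle $v+e^{i\phi}v_1$ lies in $H^*$ for all $v$ close to $v_0$. By the mean value property and a partition of unity, there is a compactly supported measure $\mathfrak m$ on $H^*$ that has the same integrals of entire functions as the measure in \eqref{eq:average}. The integrals of the elements of $\mathcal M_1$ against $\mathfrak m$ form a closed set $\mathcal M_2$.

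By \eqref{eq:f} and \eqref{eq:average}, the set $\mathcal M_2$ contains the cochain
\[
Z_j=\int\theta(v)\,e^{f_j(v,t)}\,d\mathfrak m(v)\ \sim\ Z(0)=e^F .
\]
Take the limit $w_a\to z_a$ in \eqref{eq:Fay}. It expresses $d_{z_1}\cdots d_{z_n}\tau(v;\sum[w_a,z_a])$ at $w=z$ as $\tau(v;0)$ times a polynomial in $K(z_a,z_b)$, $J(z_a)$, and $B(z_a,z_b)$. So $\mathcal M_2$ also contains a cochain asymptotic to the corresponding derivative of $Z(\sum[w_a,z_a])$. The same holds for every subset of the points.

Since $Z_j\to1$, Taylor's formula shows that the algebra generated by $\mathcal M_2$, $(1/Z_j)$, and $(\log Z_j)$ is closed. It contains a cochain asymptotic to $F$. It also contains a cochain asymptotic to
\[
\omega_n(z_1,\dots,z_n)=d_{z_1}\cdots d_{z_n}\log Z\Big(\sum_a[w_a,z_a]\Big)\Big|_{w=z}.
\]
Lemma~\ref{lem:Borel} gives the continuation along paths of length less than $L$ that avoid the finite set $\Omega^{(m+1)}$, and this set lies in the group specified in the theorem. Since $L$ is arbitrary, the theorem is proved.\qed

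\section{Hitchin curves, mirror curves, and spin Hurwitz numbers}\label{S7}

In this section we check the assumptions for three families of spectral curves.

\subsection{Hitchin curves}
Let $C$ be a compact Riemann surface with a finite, possibly empty, set of punctures. Consider a Higgs field of any rank with poles at the punctures. Assume that its spectral curve $\Sigma^\circ\subset T^*C$ is smooth, connected, and simply ramified over $C$. Assume also that the differences of the eigenvalues satisfy $|\alpha|\geq c\,|dx/x|$, $c>0$, at each puncture $x=0$. This holds when the leading polar coefficients are regular semisimple. Then (A1)--(A3) hold with $\kappa=0$, and we obtain the following statement.

\begin{corollary}
The free energy of such a curve is resurgent, and its Borel singularities are periods of the tautological form on $\Sigma^\circ$.
\end{corollary}

\subsection{Mirror curves}
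Let $\Sigma^\circ\subset(\C^*)^2$ be the zero set of a Laurent polynomial in $X,Y$ with a two-dimensional Newton polygon. Assume that it is non-degenerate, that is, the curve is smooth and the edge polynomials have simple roots. Assume that $X$ has simple ramification points on $\Sigma^\circ$ and has a zero or a pole at every puncture. The last two conditions hold after the change of framing $X\mapsto XY^k$ for all but finitely many $k$.

Take $C=\C^*$, $x=X$, $\lambda=\log Y\,dX/X$, and $\kappa=2\pi i\,dX/X$. Condition (A1) is the smoothness of the curve. As $X$ tends to $0$ or $\infty$, the branches of $Y$ have pairwise distinct leading Puiseux terms, by non-degeneracy. So the logarithms of their ratios stay away from $2\pi i\Z$, and all nontrivial roots satisfy $|\alpha|\geq c\,|dX/X|$ there. This gives (A2).

\begin{corollary}
The free energy of such a mirror curve is resurgent. Its Borel singularities lie in the group generated by $4\pi^2$ and by the periods of $\log Y\,dX/X$ over the loops along which $\log Y$ is single-valued.
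\end{corollary}

The remodeling theorem \cite{EO15,FLZ20} identifies $F_g$, $g\geq2$, with the genus $g$ Gromov--Witten potential of the corresponding semi-projective toric Calabi--Yau threefold or orbifold. The identification holds under the mirror map near the large radius point, up to the normalization of $\hbar$ and the convention for the constant maps. So the corollary proves the resurgence conjecture for these topological strings.

\subsection{Spin Hurwitz numbers}
Let $P$ be a nonconstant even polynomial and $R$ a nonzero odd polynomial. Consider the curve
\begin{equation}\label{eq:spin}
X=z\,e^{-P(R(z))},\qquad y=R(z),\qquad \lambda=y\,dX/X ,
\end{equation}
and assume that the critical points of $X$ are simple. They come in pairs $\pm p$. Let $\omega^-_{g,n}$ be defined by \eqref{eq:TR}, with $B$ replaced by $d_{z_1}d_{z_2}\log\frac{z_1-z_2}{z_1+z_2}$ and with one point taken from each pair. Let $W_{g,n}$ be the $n$-point functions of the double spin Hurwitz numbers with completed cycles associated with $P$ and $R$. After a rescaling, \cite[Theorem 7.1]{AS23} states that
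\[
W_{g,n}\prod_{a=1}^nd\log X_a=2^{-n}\omega^-_{g,n},\qquad 2g-2+n>0 .
\]

\begin{theorem}
Let the $2n$ numbers $\pm X(z_a)$ be distinct, and suppose that none of them is a critical value. Then the series $\sum_{2g-2+n>0}\hbar^{2g-2+n}W_{g,n}(z_1,\dots,z_n)$, summed over $g$, is resurgent. Its singularities lie in the group generated by the values of the actions of \eqref{eq:spin} at the points $\pm X(z_a)$.
\end{theorem}

\begin{proof}
The map $X\colon\C^*\to\C^*$ is a branched covering of infinite degree, and we take $\kappa=0$. Condition (A1) follows from $z=Xe^{P(y)}$. Over a fixed disc, all sheets but finitely many lie near $z=\infty$, where $y$ is large and $d\log y/d\log X$ is small. This gives (A3).

For (A2) it suffices to show that $|\alpha|\geq c\,|dz/z|$ when $z$ is close to $0$ or $\infty$. Let $X(z)=X(w)$ with $z\neq w$, and put $y_1=R(z)$, $y_2=R(w)$. If $z$ is close to $0$, then $w$ is large and the bound is clear. If $z$ is large, then $|dX/X|\asymp|y_1|^{\deg P}|dz/z|$, so it is enough to show that $|y_1-y_2|\geq|y_1|^{-\deg P}$. Otherwise $\Delta=P(y_2)-P(y_1)$ is small and $w=ze^\Delta$. Then $|y_2-y_1|\asymp|y_1\Delta|\asymp|y_1|^{\deg P}|y_2-y_1|$, which is impossible because $y_1\neq y_2$.

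It remains to replace Proposition~\ref{prop:formal} by its version for neutral fermions. Define $Z^-(\fc)$ by means of the $\omega^-_{g,n}$, and put
\[
\mathcal P(z_1,\dots,z_{2m})=\prod_{a<b}\frac{z_a-z_b}{z_a+z_b}\cdot\frac{Z^-\big(\sum_a[0,z_a]\big)}{Z^-(0)} .
\]
Formula \eqref{eq:graphs} holds for $Z^-$ with $E(z,z')$ replaced by $\frac{z-z'}{z+z'}$. Now $e^{C_{pp}(\zeta,\zeta)}d\zeta=dz/2z$. So the proof of Proposition~\ref{prop:formal} shows that $\mathcal P\sqrt{dz_1/z_1}$ has the Airy property at the chosen points $p$. The differentials do not depend on the choice of a point in each pair, so it has this property at the points $-p$ too.

The integral of $\omega^-_{g,n}$ from $0$ to $\infty$ vanishes, and hence $\mathcal P|_{z_1=0}=-\mathcal P|_{z_1=\infty}$. Let $\cS$ be the sheaf of spinors $\varphi(z)\sqrt{dz/z}$, where $\varphi$ is regular at $0$ and $\infty$ and $\varphi(0)=-\varphi(\infty)$. It has no cohomology. The uniqueness argument of Proposition~\ref{prop:formal} shows that $\mathcal P$ is the Pfaffian of the functions $\mathcal P(z_a,z_b)$, and that
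\[
K(z,w)=\tfrac12\,\mathcal P(z,-w)\sqrt{\frac{dz\,dw}{zw}}
\]
is the unique Szeg\H{o} kernel of $\cS$ with the Airy property.

Section~\ref{S4}, Lemma~\ref{lem:realization}, and Equation \eqref{eq:jumpK} use the behavior of $\cS$ at the punctures only through the vanishing of its cohomology. So they apply here, with $H^*\ni0$ the set of twists for which the cohomology vanishes. As in Section~\ref{sec:proof}, the entries of the kernels and of their regular parts at the points $\pm X(z_a)$, together with their derivatives in $v$ at $v=0$ and with $t$, generate a closed algebra of cochains. In the limit $w_a\to z_a$, the Pfaffian formula for $\mathcal P(z_1,-w_1,\dots,z_n,-w_n)$ expresses our series as a polynomial in the expansions of these entries. Lemma~\ref{lem:Borel} completes the proof.
\end{proof}

\end{document}
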